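\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Gr}{Gr}
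\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pair}{Pair}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The Hodge index theorem for complex spaces]{Gysin Coherence and the Hodge Index Theorem for Arbitrary Complex Analytic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{57R20, 55N33, 32S35, 32S60, 14C40, 58J20}

\keywords{Gysin transfer, Characteristic Classes, Complex Spaces, Intersection Homology, Goresky-MacPherson $L$-classes, Hodge modules, Signature}

\begin{abstract}
Banagl, Sch\"urmann and Wrazidlo proved that the intersection Hirzebruch class $IT_{1,*}$ is Gysin coherent on Cohen-Macaulay projective varieties. Tan has since identified this class with the Goresky-MacPherson $L$-class for compact algebraic varieties. We prove that the two classes agree on every pure-dimensional complex analytic space, which need not be algebraic, K\"ahler, compact, or embeddable in a manifold. The equality extends to all polarizable Hodge modules. In degree zero, it expresses the signature of any compact complex space through Euler characteristics of coherent sheaves. We also prove the Gysin formula for $IT_{y,*}$, for all $y$ and all singularities, under Whitney transversality alone. For $y=1$ and compact spaces, it holds even for normally nonsingular inclusions that are not holomorphic.
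\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We prove the characteristic class version of the Hodge index theorem for all complex analytic spaces, and we establish Gysin coherence of the intersection Hirzebruch classes in the same generality.

Brasselet, Sch\"urmann and Yokura \cite{bsy} attach to a pure-dimensional algebraic variety $X$ a homology class $IT_{y,*}(X)$, built from the Hodge filtration of the intersection complex. The conjecture that $IT_{1,*}(X)$ is the Goresky-MacPherson class $L_*(X)$ goes back to Cappell and Shaneson, see \cite[Remark 5.4]{bsy}. Banagl, Sch\"urmann and Wrazidlo \cite{bsw} approached it through the notion of a Gysin coherent characteristic class \cite{bw}, whose principal axiom is a restriction formula for transverse intersections with smooth subvarieties. Their main theorem verifies the axioms for $IT_{1,*}$ on Cohen-Macaulay projective varieties, with a notion of transversality that includes Tor-independence. It implies the conjecture for Schubert varieties in Grassmannians.

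Both sides of the conjecture make sense on any complex space. Indeed, Saito's theory of Hodge modules \cite{saito88,saito90} is analytic, and Levy \cite{levy} has extended the Riemann-Roch transformation to complex spaces. Our main result, Theorem \ref{thm.main}, reads as follows.

\begin{thm*}
For every polarizable Hodge module $M$ on a complex space $X$, the Hirzebruch class $MHT_{1,*}(M)$ equals the $L$-class of the normalized polarization of $M$. In particular,
\[ IT_{1,*}(X)=L_*(X)\quad\text{in } H^{\BM}_*(X;\Q) \]
for every pure-dimensional complex space $X$.
\end{thm*}

For compact $X$ of dimension $d$, put $I\Omega^p_X=\Gr^F_{-p}\DR(IC^H_X)[p-d]$. On a manifold this is the sheaf of holomorphic $p$-forms. In degree zero we obtain Corollary \ref{cor.signature}.

\begin{cor*}
The intersection homology signature of a compact complex space $X$ of pure dimension $d$ is $\sum_p\chi(X,I\Omega^p_X)$. If $d$ is even, it is congruent to $(-1)^{d/2}\chi(IH^*(X))$ modulo $4$.
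\end{cor*}

For algebraic varieties, this formula comes from the Hodge structure on intersection cohomology. In general no such structure exists, and already for manifolds the formula rests on the Atiyah-Singer theorem. We know of no earlier proof for general singular spaces.

The main theorem of \cite{bsw} now takes the following form (Theorems \ref{thm.gysiny} and \ref{thm.gysintop}).

\begin{thm*}
Let $X$ be a pure-dimensional complex space.
\begin{enumerate}
\item Suppose that $X$ is closed in a complex manifold $W$, and let $W'\subset W$ be a closed complex submanifold with normal bundle $N$ that is transverse to a complex Whitney stratification of $X$. Then $g\colon X\cap W'\hookrightarrow X$ satisfies
\[ g^!IT_{y,*}(X)=T^*_y(N)\cap IT_{y,*}(X\cap W'). \]
\item Suppose that $X$ is compact. Then every normally nonsingular inclusion $g\colon X'\hookrightarrow X$ of a compact pure-dimensional complex space, holomorphic or not, with normal bundle $\nu$ satisfies
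\[ g^!IT_{1,*}(X)=L^*(\nu)\cap IT_{1,*}(X'). \]
\end{enumerate}
\end{thm*}

Part (1) is a fairly direct consequence of Saito's results on non-characteristic restriction, and its algebraic case may be known to experts. Part (2) depends on the main result and fails for every $y\neq1$.

The conjecture has been studied mainly for compact algebraic varieties. Fern\'andez de Bobadilla, Pallar\'es and Saito \cite{fp,fps} settled it for rational homology manifolds. In \cite{fps} they also showed that the cobordism class of a suitably signed polarization commutes with direct images, and we adapt their argument in Section \ref{sec.lclasses}. Aligholi, Maxim and Sch\"urmann \cite{ams} treated toric varieties, Schubert varieties and threefolds, among others, and raised the question for general Hodge modules. The closest work is the recent preprint of Tan \cite{tan}, which proves the conjecture, together with its Hodge module version, for all compact algebraic varieties. Tan computes both classes for a variation of Hodge structure with normal crossing singularities. He works on a smooth projective cover of a root stack and uses Rees deformations of the intersection complex. Our proof does not use his theorem. Like \cite{tan}, we work rationally, and we do not address the refinement in $K$-homology proposed by Aligholi \cite{aligholi}.

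The difficulty in the analytic category is that a complex manifold may have no nonconstant meromorphic functions and no suitable branched covers. We obtain both by passing to an open subset of a vector bundle over it. This increases the dimension and destroys compactness, so we argue by induction on the \emph{codimension} of the homology class, for all spaces at once. Noncompact spaces are thus needed even for the Corollary. By degenerating a meromorphic function to a constant, we show that the leading term of the difference of the two classes is unaffected by twisting with roots of that function. After such a twist, no monodromy around a boundary component has the eigenvalue $1$. The unipotent part of the monodromy can then be deformed away without losing Poincar\'e duality, and the $G$-signature theorem completes the computation (Section \ref{sec.nc}).

This last deformation passes through connections that are not flat. We control it in Section \ref{sec.almostflat} by signatures with almost flat coefficients, an idea found in work of Hilsum and Skandalis \cite{hs} and of Gromov \cite{gromov}. We use the formalism of Higson and Roe \cite{hr} and a local-to-global argument in the style of Ranicki and Weiss \cite{rw}. Our covers are modelled on those of Bloch-Gieseker \cite{bg} and Kawamata \cite{kawamata}. Twists by powers of a function are used to compare signatures with Hodge filtrations, in a different setting, by Davis and Vilonen \cite{dv}.

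\textbf{Notation.}
Complex spaces are reduced, Hausdorff, second countable and finite-dimensional. Homology and cohomology have rational coefficients. As $H^{\BM}_k(X)$ is dual to $H^k_c(X)$, it is the inverse limit of the groups $H^{\BM}_k(U)$ over relatively compact open sets $U\subset X$. Replacing $X$ by such a set is called \emph{shrinking}, and identities between classes may be checked after shrinking. We write $\ch_{(2)}=\sum_k2^k\ch_k$. The class $T^*_y$ belongs to the power series $a(1+y)/(1-e^{-a(1+y)})-ay$, so that $T^*_1=L^*$.

\section{Hodge-Theoretic Characteristic Classes of Complex Spaces}\label{sec.hodge}

In this section we define $IT_{y,*}$ for complex spaces and state the results of Levy and Saito on which we rely. The algebraic theory is explained in \cite{schmsri}.

\subsection{The Todd Transformation}
Let $K_0(X)$ be the Grothendieck group of coherent analytic sheaves on $X$. After shrinking, a coherent sheaf on a larger space with support in $X$ also has a class in $K_0(X)$.

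\begin{lemma}\label{lem.devissage}
Let $\cF$ be a coherent sheaf and $\mathcal I$ a coherent ideal on $X$. After shrinking, $[\cF]$ is an integral combination of classes $\rho_*[\cE]$, where $\rho\colon Y\to X$ is proper, $\cE$ is a vector bundle on the manifold $Y$, and $\mathcal I\cO_Y$ is either zero or the ideal of a divisor with simple normal crossing support.
\end{lemma}

\begin{proof}
After filtering $\cF$, we may assume that it is a sheaf on an irreducible subspace $Z$. Flattening and resolution of singularities give a proper modification $\rho\colon Y\to Z$ of the required kind such that $\cE=\rho^*\cF/\text{torsion}$ is locally free. Then $[\cF]-\rho_*[\cE]$ is represented by sheaves with smaller support, and induction applies.
\end{proof}

Composing Levy's transformation with the Chern character gives the following.

\begin{thm}[Levy \cite{levy}]\label{thm.levy}
For complex spaces $X$ there are homomorphisms $\tau_*\colon K_0(X)\to H^{\BM}_{2*}(X)$ that commute with proper direct images and satisfy $\tau_*[\cE]=\ch(\cE)\td(X)\cap[X]$ when $\cE$ is a vector bundle on a manifold $X$.
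\end{thm}

By Lemma \ref{lem.devissage}, these two properties determine $\tau_*[\cF|_U]$ for relatively compact $U$, and the resulting classes are compatible with restriction. We take their limit as the definition of $\tau_*[\cF]$. Thus $\tau_*$ also commutes with restriction to open sets. On algebraic sheaves it is the Baum-Fulton-MacPherson transformation, which has the same two properties.

\begin{prop}\label{prop.todd}
\begin{enumerate}
\item For a vector bundle $\cE$, we have $\tau_*[\cE\otimes\cF]=\ch(\cE)\cap\tau_*[\cF]$.
\item For a holomorphic submersion $q$ of manifolds, $\tau_*[q^*\cF]=\td(T_q)\cap q^!\tau_*[\cF]$.
\item Let $f\colon W'\hookrightarrow W$ be a closed embedding of complex manifolds with normal bundle $N$ and Thom class $u\in H^*(W,W\setminus W')$. Let $X$ be a complex space over $W$, and let $X'\subset X$ be the preimage of $W'$. Put $f^*_K[\cF]=\sum_i(-1)^i[\operatorname{Tor}_i^{\cO_W}(\cF,\cO_{W'})]$. Then
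\[ u\cap\tau_*[\cF]=\td(N)\cap\tau_*f_K^*[\cF]\quad\text{in }H^{\BM}_*(X'). \]
\end{enumerate}
\end{prop}

\begin{proof}
Each formula is compatible with proper direct images, by the projection formula and base change. Lemma \ref{lem.devissage} therefore reduces (1) and (2) to vector bundles on manifolds, where they are clear. Together with (1), it reduces (3) to $\cF=\cO_Y$ for a manifold $Y$ in which the preimage of $W'$ is either $Y$ or a divisor $E=E_1+\dots+E_m$. Here the $E_i$ are smooth and need not be distinct.

In the first case, (3) is the identity $\td(N)\ch(\lambda_{-1}N^*)=c_{\mathrm{top}}(N)$. In the second, let $R=N|_E/\cO_E(E)$ be the excess bundle. The Koszul complex gives $f_K^*[\cO_Y]=\lambda_{-1}R^*$, and $u\cap[Y]=c_{\mathrm{top}}(R)\cap[E]$. Filter $\cO_E$ with quotients $\cO_{E_i}(-E_1-\dots-E_{i-1})$. If $e_i\in H^2(Y,Y\setminus E)$ is the class of $E_i$, then the sum of their Todd classes telescopes to
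\[ \tau_*[\cO_E]=(1-\exp(-e_1-\dots-e_m))\td(Y)\cap[Y]=\td(\cO(E))^{-1}\td(Y)\cap[E]. \]
Now multiply by $\ch(\lambda_{-1}R^*)=c_{\mathrm{top}}(R)\td(R)^{-1}$.
\end{proof}

\subsection{Hodge Modules}
A \emph{Hodge module} will mean a polarizable pure $\Q$-Hodge module in the analytic category. On a singular space it is defined through local embeddings, see \cite[5.3.12]{saito88} and \cite[2.1]{saito90}. On a manifold, $(\cM,F)$ denotes the filtered left $\mathcal D$-module underlying $M$. A \emph{variation} on a pure-dimensional space will mean a polarizable variation of $\Q$-Hodge structure with quasi-unipotent local monodromy, given on a smooth dense open set with analytic complement. We use the following theorems of Saito.

\begin{enumerate}
\item[(H1)] A variation $V$ on $Z$ determines a Hodge module $IC_Z(V)$. Every Hodge module on $X$ is a locally finite direct sum of these, with $Z\subset X$ closed and irreducible \cite[Theorem 3.21]{saito90}.

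\item[(H2)] Let $\rho\colon Y\to X$ be a projective morphism from a manifold, $\eta$ a relatively ample class, and $S$ a polarization of $M$. The filtered direct image is strict, and the $\cH^i\rho_*M$ are Hodge modules satisfying hard Lefschetz. The primitive part $M_r\subset\cH^{-r}\rho_*M$ is polarized by $(\rho_*S)(\cdot,\eta^r\cdot)$, up to a sign depending only on $r$ \cite[Th\'eor\`eme 5.3.1]{saito88}.

\item[(H3)] Let $M=IC(V)$ on the product of a manifold with a disc, with coordinate $t$ on the disc. The nearby cycles $\psi_tM$ have underlying filtered module $\bigoplus_{-1<\alpha\le0}\cM^{\ge\alpha}/\cM^{>\alpha}$, formed from the Kashiwara-Malgrange filtration. The maps $t\colon F_q\cM^{>-1}\to F_q\cM^{>0}$ are isomorphisms of coherent sheaves. The graded object of the monodromy filtration is $\bigoplus_r\bigoplus_{j=0}^rN^jM_r$. The primitive part $M_r$ is a Hodge module polarized by $(\psi_tS)(\cdot,N^r\cdot)$, and $N^jM_r\cong M_r(j)$ \cite[3.2.1, 5.1.6, 5.2.10]{saito88}.

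\item[(H4)] Let $V$ be a variation on the complement $j\colon U\hookrightarrow Y$ of a normal crossing divisor $D$ in a $d$-dimensional manifold. Let $\overline V$ be the Deligne extension whose residues have eigenvalues in $[0,1)$. The filtered de Rham complex of $j_*V[d]$ is filtered quasi-isomorphic to $\Omega_Y^\bullet(\log D)\otimes\overline V[d]$ \cite[3.11]{saito90}. We need this only when $j_!V=Rj_*V$, in which case $j_*V[d]=IC_Y(V)$.

\item[(H5)] Let $f$ be a holomorphic map of manifolds that is transverse to a Whitney stratification adapted to $M$. Then $L^if^*\Gr^F\cM=0$ for $i\ne0$, and $(f^*\cM,f^*F)$ underlies a Hodge module whose perverse sheaf is the shifted inverse image. See \cite[Lemma 2.25]{saito90} and \cite[Theorem 9.3]{schnell}.
\end{enumerate}

The sheaves $\cH^i\Gr^F_p\DR(M)$ are coherent $\cO_X$-modules and do not depend on local embeddings \cite[Lemme 3.2.6]{saito88}.

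\begin{defn}
For a Hodge module $M$ on $X$, put
\[ MHC_y(M)=\sum_{i,p}(-1)^i[\cH^i\Gr^F_{-p}\DR(M)](-y)^p. \]
The sum is finite after shrinking. The class $MHT_{y,*}(M)$ is obtained from $\tau_*MHC_y(M)$ by multiplying the component of degree $2k$ by $(1+y)^{-k}$. If $X$ has pure dimension $d$, put $IC_X^H=IC_X(\Q)$ and $IT_{y,*}(X)=(-1)^dMHT_{y,*}(IC^H_X)$.
\end{defn}

If $X$ is closed in a manifold $W$, then adding up the terms of the de Rham complex gives
\begin{equation}\label{eq.series}
MHC_y(M)=(-1)^{\dim W}\lambda_y(T^*W)\sum_q[\Gr^F_q\cM](-y)^{-q}
\end{equation}
as formal Laurent series in $y^{-1}$ over $K_0(X)$.

\begin{prop}\label{prop.hodgeside}
\begin{enumerate}
\item In the situation of {\rm(H2)}, we have $\rho_*MHT_{1,*}(M)=\sum_{r\text{ even}}MHT_{1,*}(M_r)$.
\item Let $Y$ be a manifold and $M=IC(V)$ for a variation $V$ on $Y\times\PP^1$. Let $M^b_r$ be the primitive parts of the nearby cycles $\psi_bM$ along $Y\times\{b\}$. Then $\sum_{r\text{ even}}MHT_{1,*}(M^b_r)$ is the same for $b=0$ and $b=1$.
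\end{enumerate}
\end{prop}

\begin{proof}
A Tate twist multiplies $MHC_1$ by $-1$. Hence the Lefschetz string of length $r+1$ generated by $M_r$ contributes $MHC_1(M_r)$ for even $r$, and zero for odd $r$.

The functor $\Gr^F\DR$ commutes with proper direct images \cite[2.3.7]{saito88}. By strictness, there is a spectral sequence from $\cH^a\Gr^F_p\DR(\cH^i\rho_*M)$ to $R^{a+i}\rho_*\Gr^F_p\DR(M)$. It is independent of local embeddings of $X$, and it proves (1).

For (2), let $\cM'\subset\cM$ be the subsheaf that equals $\cM^{>-1}$ along the two fibers and $\cM$ elsewhere. Put $\mathcal G_q=\Gr^F_q\cM'$. By (H3), $t-b$ acts injectively on $\mathcal G_q$ near $Y\times\{b\}$, and the cokernel has class $[\Gr^F_q\psi_b\cM]$. This class is therefore the direct image of $[\mathcal G_q]-[\mathcal G_q\otimes\cO_{\PP^1}(-1)]$ under the projection to $Y$, for both values of $b$. Now apply \eqref{eq.series}.
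\end{proof}

\section{$L$-Classes of Self-Dual Complexes and of Hodge Modules}\label{sec.lclasses}

We recall the construction of $L$-classes by transverse slices \cite{gm,cs}, in a form that allows noncompact spaces and Hermitian pairings. We then fix the sign of a polarization and prove the topological counterpart of Proposition \ref{prop.hodgeside}.

\subsection{Self-Dual Complexes}
Let $\omega_X$ be the dualizing complex. A \emph{self-dual complex of degree $d$} is a subanalytically constructible complex $F$ of $\C$-vector spaces with a perfect pairing $F\otimes\overline F\to\omega_X[-2d]$ that is Hermitian in the graded sense. On a compact space $Z$, we let $\sign(Z;F)$ be the signature of the Hermitian form
\begin{equation}\label{eq.form}
(\alpha,\beta)\longmapsto i^{d^2}\int_Z\alpha\cup\overline\beta\quad\text{on }H^d(Z;F).
\end{equation}
We make $F[1]$ self-dual of degree $d-1$ by multiplying the pairing of $\alpha$ and $\beta$ by $-i(-1)^{|\alpha|}$, where $|\alpha|$ is the degree in $F$. This leaves \eqref{eq.form} unchanged, whatever the value of $d$. Shifts of self-dual complexes are always understood in this sense.

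By Serre's theorem, $H^{2k}_c(X)$ is the rationalization of compactly supported stable cohomotopy. Represent a cohomotopy class $u$ by a smooth map $\phi\colon X\times\C^N\to S^{2k+2N}$ that is constant outside a compact set. Fix a Whitney stratification adapted to $F$. Let $Z$ be a compact fiber of $\phi$ over a value that is regular on all strata. We call $Z$ a \emph{slice}. The pullback of $F$ to $Z$ is self-dual of degree $d-k$. Its signature is invariant under homotopies of $\phi$, by Poincar\'e-Lefschetz duality, and it is additive in $u$. Hence
\[ \langle u,L_*(F)\rangle=\sign(Z;F) \]
defines a class $L_*(F)\in H^{\BM}_{2*}(X)$. If $X$ has pure dimension $d$ and $F=IC_X[-d]$ carries the intersection pairing, this is the Goresky-MacPherson class $L_*(X)$.

\begin{lemma}\label{lem.lprops}
The class $L_*$ is additive, is invariant under shifts, and commutes with open restriction and proper holomorphic direct image. If $F$ has degree $0$ and is constructible for a complex stratification, then the following hold as well.
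\begin{enumerate}
\item $L_*(F)=L_*({}^p\cH^0F)$. If $F$ is perverse and $F'\subset F$ is isotropic, then $L_*(F)=L_*(F'^\perp/F')$.
\item If $F$ lives on $Y\times\PP^1$, then its nearby cycle complexes, which are self-dual of degree $-1$, satisfy $L_*(\psi_0F)=L_*(\psi_1F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a proper map $\rho$, choose a value that is regular for both $\phi$ and $\phi\circ(\rho\times\mathrm{id})$, and use proper base change. The other general properties are immediate.

Assertion (1) is cobordism invariance, compare \cite{cs,youssin}. In both cases $F$ has a finite self-dual filtration with the stated middle term. On a slice transverse to all terms, we get a spectral sequence with duality. The signature does not change from one page to the next, and on the first page only the middle term contributes.

For (2), shrink $Y$ so that the projection to $\PP^1$ has finitely many stratified critical values. Join $0$ to $1$ by a polygonal arc whose interior $\gamma$ avoids them. The direct image of $F|_{Y\times\gamma}$ to $Y\times\overline\gamma$ is constructible, and it restricts at the ends to $\psi_0F$ and $\psi_1F$. Choose a slice $Z$ for $Y$ such that $Z\times\overline\gamma$ is transverse to a stratification adapted to this direct image. By Poincar\'e-Lefschetz duality, the image of
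\[ H^*(Z\times\gamma;F)\longrightarrow H^*(Z;\psi_0F)\oplus H^*(Z;\psi_1F) \]
is Lagrangian for the difference of the two forms. So the two signatures agree.
\end{proof}

On a complex manifold $Y$ of dimension $d$, a pairing of degree $d$ takes values in $\C_Y$. It can therefore be pulled back along smooth maps, and it stays perfect if the map is transverse to the strata. The next lemma is a standard argument of Sullivan.

\begin{lemma}\label{lem.ell}
Let $F$ be self-dual of degree $d=\dim Y$. There is a unique class $\ell(F)\in H^{2*}(Y)$ such that
\[ \sign(P;g^*F)=\langle g^*\ell(F)\,L^*(P),[P]\rangle \]
for all transverse maps $g\colon P\to Y$ from closed oriented manifolds of even dimension. It commutes with pullback along holomorphic submersions, and $L_*(F)=\ell(F)L^*(Y)\cap[Y]$.
\end{lemma}

\begin{proof}
By transversality and duality, the left side is a homomorphism on $\Omega^{SO}_{2*}(Y)$. Taking the product of $P$ with a closed $4l$-manifold multiplies it by the signature of that manifold. The map $[P,g]\mapsto g_*(L^*(P)\cap[P])$ identifies $\Omega_*^{SO}(Y)\otimes_{\Omega_*^{SO}}\Q$ with $H_*(Y)$, where $\Q$ is a module via the signature. This gives existence and uniqueness, and uniqueness gives naturality. For the last formula, take for $P$ a slice, which has trivial stable normal bundle over $Y$.
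\end{proof}

\subsection{Normalized Polarizations}
For a polarized Hodge structure or variation $V$, let $h_V$ be the flat Hermitian form obtained from the polarization and scaled to have sign $(-1)^p$ on $V^{p,q}$. A polarization $S$ of a Hodge module $M$ of weight $w$ is a $(-1)^w$-symmetric pairing with values in $\omega_X(-w)$. Trivialize Tate twists by $2\pi i$ and put
\[ h_M(\alpha,\beta)=c_wS(\alpha,\overline\beta). \]
Here $c_w\in\{\pm i^w\}$ is chosen so that, over a point, $h_M$ has the signs just described. This makes the complexified perverse sheaf of $M$ self-dual of degree $0$. We write $L_*(M)$ for its $L$-class. Polarizations form a convex cone, so $L_*(M)$ does not depend on $S$.

\begin{lemma}\label{lem.signs}
The following hold up to positive factors.
\begin{enumerate}
\item For a smooth variation $V$ on a $d$-dimensional manifold, $h_{V[d]}$ is the shift of $(-1)^dh_V$.
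\item In {\rm(H2)}, the form induced by $h_M$ on $\cH^0\rho_*M=\bigoplus_j\eta^jM_{2j}$ is the orthogonal sum of the forms $h_{M_{2j}}$.
\item In {\rm(H3)}, the form induced by $h_M$ on the middle graded piece $\bigoplus_jN^jM_{2j}$ of $\psi_tM$ is the orthogonal sum of the forms $-h_{M_{2j}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lefschetz decompositions are orthogonal. By (H2), (H3) and the description of polarizations of smooth Hodge modules \cite[5.4.3]{saito88}, each assertion therefore holds up to a universal sign. The sign depends only on $(w,d)$ in (1), and only on $(w,j)$ in (2) and (3). We determine these signs from examples. Let $H$ be a nonzero polarized Hodge structure of arbitrary weight.

The identity map shows that the sign in (2) is $+1$ for $j=0$. Next, map a $d$-dimensional abelian variety to a point, with $M=H[d]$. A holomorphic $d$-form $\Omega\neq0$ is primitive and satisfies $i^{d^2}\int\Omega\wedge\overline\Omega>0$. So $(-1)^dh_H$ induces a form of sign $(-1)^{p+d}$ on $H^{p,q}\otimes\Omega$. This is the normalized sign for the type $(p+d,q)$, which proves (1). The same module on $\PP^{2j}$ now proves (2), since $\int\eta^{2j}>0$.

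For (3), let $R$ be the weight one variation of a family of elliptic curves acquiring a node, and take $V=H\otimes\operatorname{Sym}^{2j}R$ on the punctured disc. By (1), the form on the nearby fiber is $-h_V$. The form on $\operatorname{Sym}^{2j}R$ has signature $\sum_{p=0}^{2j}(-1)^p=1$. It is thus positive on the middle graded piece of the monodromy filtration, which is a line. The induced form is therefore $-h_H$. On the other hand, $M_{2j}=H(-2j)$ has normalized form $h_H$.
\end{proof}

Define the \emph{defect} of a Hodge module by
\[ \delta(M)=L_*(M)-MHT_{1,*}(M). \]
It is additive on direct sums.

\begin{prop}\label{prop.defect}
\begin{enumerate}
\item In the situation of {\rm(H2)}, we have $\rho_*\delta(M)=\sum_{r\text{ even}}\delta(M_r)$.
\item In the situation of Proposition \ref{prop.hodgeside}(2), we have $\sum_{r\text{ even}}\delta(M_r^0)=\sum_{r\text{ even}}\delta(M_r^1)$.
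\end{enumerate}
\end{prop}

\begin{proof}
These identities hold for $L_*$ by Lemmas \ref{lem.lprops} and \ref{lem.signs}, and for $MHT_{1,*}$ by Proposition \ref{prop.hodgeside}.
\end{proof}

\section{Signatures of Almost Flat Cellular Sheaves}\label{sec.almostflat}

This section is independent of Hodge theory. We define a signature for sheaves on finer and finer triangulations whose defining identities hold only in the limit. In Proposition \ref{prop.index}, we compare it with the index of a twisted signature operator.

\subsection{Asymptotic Poincar\'e Complexes}
Let $\cQ$ be the $C^*$-category whose objects are sequences $(H_n)$ of Hilbert spaces. Its morphisms are bounded sequences of operators, modulo sequences that tend to zero in norm. Sesquilinear pairings are treated in the same way.

Let $(H,b)$ be a finite cochain complex in $\cQ$, with a graded Hermitian chain pairing $h\colon H^k\times H^{-k}\to\C$. Define $\Sigma$ by
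\[ \langle\Sigma\alpha,\beta\rangle=(-1)^{k(k-1)/2}h(\alpha,\beta),\qquad\alpha\in H^k. \]
Then $\Sigma=\Sigma^*$ and $\Sigma b+b^*\Sigma=0$. We call $H$ a \emph{Poincar\'e complex} if $\Sigma$ is represented by compact operators and is a homotopy equivalence $(H,b)\to(H,-b^*)$.

Put $B=b+b^*$. The mapping cone of $\Sigma$ is contractible, so the sum of its differential and the adjoint is invertible. This sum is $\left(\begin{smallmatrix}B&\Sigma\\ \Sigma&B\end{smallmatrix}\right)$, so $B\pm\Sigma$ are invertible. For large $n$, the positive spectral projections of $B_n+\Sigma_n$ and $B_n-\Sigma_n$ differ by a compact operator. We define $\sign(H)$ to be their relative index, which in finite dimensions is the difference of their ranks. It is a sequence of integers, well defined up to finitely many terms. The definition and the next lemma follow \cite{hr}.

\begin{lemma}\label{lem.hr}
The signature is additive, changes sign with $h$, and is constant along norm continuous paths of Poincar\'e complexes. If $v\colon H\to H'$ is a homotopy equivalence and $v^*\Sigma'v$ is homotopic to $\Sigma$, then $\sign(H)=\sign(H')$.
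\end{lemma}

\begin{proof}
The first assertions are properties of the relative index. For the last, linear interpolation allows us to assume $\Sigma=v^*\Sigma'v$. Pull back along $v\oplus1$ the forms on $H'\oplus H'$ obtained by tensoring $\Sigma'$ with the matrices
\[ \begin{pmatrix}\cos\theta&\sin\theta\\ \sin\theta&-\cos\theta\end{pmatrix},\qquad0\le\theta\le\pi. \]
This is a path of Poincar\'e structures on $H\oplus H'$ from $\Sigma\oplus-\Sigma'$ to its negative. Hence $\sign(H)-\sign(H')$ equals its own negative.
\end{proof}

Suppose that the $H_n$ are finite-dimensional and that all identities hold exactly. Fix a large $n$, and apply the lemma to the inclusion of the cohomology into $H_n$, viewed as a constant sequence. We find that $\sign(H)_n$ is the usual signature of $h$ on the cohomology of degree zero.

\subsection{Systems}
Let $K$ be a finite simplicial complex with ordered vertices. Let $K_n$ be the edgewise subdivision, which cuts each $k$-simplex into $n^k$ simplices. When lengths are multiplied by $n$, the stars of the simplices of all the $K_n$ fall into finitely many isometry types.

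A \emph{system} $A$ consists of graded Hilbert spaces $A(\sigma)$, one for every $n$ and every $\sigma\in K_n$, with differentials and with restriction maps $A(\sigma)\to A(\tau)$ for $\sigma\le\tau$. The degrees lie in a fixed finite range, and all maps are uniformly bounded. The identities of a functor from the face poset to complexes are required to hold up to \emph{negligible} errors, that is, errors tending to zero as $n\to\infty$, uniformly in the simplices. Morphisms and pairings are uniformly bounded, are compatible with restriction up to negligible errors, and are taken modulo negligible ones. A morphism is an \emph{equivalence} if, in this sense, it has a homotopy inverse on each stalk $A(\sigma)$. These inverses and homotopies must be uniformly bounded, but need not commute with restriction. A system is \emph{finite} if its stalks have bounded finite dimension.

A system $I$ is \emph{injective} if $I(\sigma)=\bigoplus_{\tau\ge\sigma}I_\tau$ for graded spaces $I_\tau$, with the projections as restriction maps. A graded morphism $A\to I$ is then the same as a bounded family of maps $A(\tau)\to I_\tau$. In particular, the differential of $I$ has components $I_\tau\to I_{\tau'}$ with $\tau'\le\tau$, and $\Gamma I=\bigoplus_\tau I_\tau$ is a complex in $\cQ$. All direct sums carry the $\ell^2$-norm.

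The cellular dualizing complex is the injective system $\omega$ for which $\omega_\tau$ is the orientation line of $\tau$, placed in degree $-\dim\tau$. Its differential is the simplicial boundary. We associate three objects with a system $A$:
\begin{itemize}
\item the complex $\Pair(A)$ of sesquilinear pairings $A\times A\to\omega$, that is, of bounded families $h_\tau\colon A(\tau)\times A(\tau)\to\omega_\tau$;
\item the injective system $A^\vee$ with $(A^\vee)_\tau=\overline{A(\tau)}^{\,*}\otimes\omega_\tau$;
\item the \v{C}ech complex $C(A)=\bigoplus_\sigma A(\sigma)\otimes\omega_\sigma^*$ in $\cQ$, whose conjugate dual is $\Gamma A^\vee$.
\end{itemize}
A \emph{form} on $A$ is a Hermitian cycle of degree zero in $\Pair(A)$. It is \emph{perfect} if the induced morphism $A\to A^\vee$ is an equivalence.

\begin{lemma}\label{lem.systems}
\begin{enumerate}
\item An equivalence $A\to A'$ induces quasi-isomorphisms on $\Pair(-)$ and on $\Hom(-,I)$ for injective $I$. It also induces an equivalence $A'^\vee\to A^\vee$ and a homotopy equivalence $C(A)\to C(A')$.
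\item For injective $I$, restriction to the vertices is a homotopy equivalence $\Gamma I\to C(I)$.
\item Every finite system $A$ admits an equivalence to a finite injective system.
\end{enumerate}
\end{lemma}

\begin{proof}
Each construction in (1) is filtered by the dimension of the indexing simplex. The filtration has length at most $\dim K+1$ and splits if differentials are ignored. On the graded pieces only the differentials of the stalks survive, so the claims hold there by assumption. They follow in general by induction along the filtration.

For (2), filter by the dimension of the index $\tau$ of $I_\tau$. On graded pieces the map is $I_\tau$ tensored with the inclusion of the constants into the cochains of the closed simplex $\overline\tau$. This is a homotopy equivalence.

For (3), put $I_\tau=\bigoplus_{\tau=\tau_0<\dots<\tau_k}A(\tau_k)[-k]$. Then $I(\sigma)$ is the cochain complex of the poset $\{\tau\ge\sigma\}$ with coefficients in $A$. Inserting the least element $\sigma$ into chains contracts it onto $A(\sigma)$.
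\end{proof}

Let $(A,h)$ be a finite system with a perfect form. Choose $A\to I$ as in (3). By (1), there is a form $h^I$ on $I$ whose restriction to $A$ is homotopic to $h$; it can be made Hermitian by averaging. The morphism $I\to I^\vee$ is an equivalence of injective systems, hence a homotopy equivalence by (1). The sum $\sum_vh^I_v$ over the vertices is a pairing on $\Gamma I$ whose adjoint is
\[ \Gamma I\longrightarrow\Gamma I^\vee=\overline{C(I)}^{\,*}\longrightarrow\overline{\Gamma I}^{\,*}. \]
By (2), $\Gamma I$ is a Poincar\'e complex. We put $\sign(A,h)=\sign(\Gamma I)$. By (1) and Lemma \ref{lem.hr}, this is independent of the choices.

\begin{lemma}\label{lem.paths}
\begin{enumerate}
\item Let $(A^t,h^t)$, $t\in[0,1]$, be finite systems with perfect forms and fixed stalks. If all structure maps are continuous in $t$, uniformly in $n$ and in the simplices, then $\sign(A^0,h^0)=\sign(A^1,h^1)$.
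\item If $(A,h)$ satisfies all identities exactly, then for large $n$ its signature is that of the self-dual complex of sheaves which it defines on $|K_n|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The contraction in Lemma \ref{lem.systems}(3) is explicit, and $h^I$ is obtained from it by a finite induction. So the differential and the form of $\Gamma I$ can be given by fixed local polynomial formulas in the structure maps. In (1) we thus obtain a norm continuous path of Poincar\'e complexes. In (2) we obtain the global sections of an actual injective resolution, with the pairing of Verdier duality.
\end{proof}

\subsection{Comparison with the Signature Operator}
Let a finite group $G$ act smoothly on a closed oriented manifold $Q$ of dimension $2p$, preserving the orientation. Let $\pi\colon Q\to Q/G$ be the projection and $\kappa\colon G\to\{\pm1\}$ a character. Choose an invariant metric and an equivariant smooth triangulation \cite{illman}. After two barycentric subdivisions, the quotient is a simplicial complex $K$, and the $K_n$ lift to $Q$. A smooth triangulation is bi-Lipschitz. We write $\hat\sigma$ for the barycenter of $\sigma$.

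The $\kappa$-eigensheaf of $\pi_*\C_Q[p]$ defines a finite system $\cS$ with a perfect form. Let $e$ be an invariant smooth function on $Q$ with values in the orthogonal projections of $\C^N$, and let $E$ be its image bundle. Let $\cS\otimes E$ be the system with stalks $\cS(\sigma)\otimes E_{\hat\sigma}$, in which $E_{\hat\sigma}$ maps to $E_{\hat\tau}$ by $e(\hat\tau)$. It is an orthogonal summand of $\cS^N$, so it inherits a perfect form.

\begin{prop}\label{prop.index}
For large $n$, the signature of $\cS\otimes E$ is the multiplicity of $\kappa$ in the index of the signature operator of $Q$ twisted by $E$.
\end{prop}

\begin{proof}
At stage $n$, multiply lengths on $Q$ by $n$. Let $U_\sigma\subset Q$ be the preimage of the open star of $\sigma$. Let $\cA(\sigma)$ be the $\kappa$-part of the complex of forms $\alpha$ on $U_\sigma$ with $\alpha,\dd\alpha\in L^2$, shifted by $p$ and equipped with the graph norm. Let $H$ be the corresponding complex on $Q$. The components of the $U_\sigma$ are uniformly bi-Lipschitz to a ball. By the $L^2$ Poincar\'e lemma, the inclusion $\cS\to\cA$ of the locally constant functions is an equivalence.

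Choose a partition of unity $(\phi_v)$ indexed by the vertices of $K_n$, with uniformly bounded Lipschitz constants and with $\phi_v$ compactly supported in $U_v$. For example, replace each barycentric coordinate $\mu_v$ by $\max(\mu_v-c,0)$ with a small fixed $c$, and renormalize. The usual \v{C}ech-de Rham homotopies involve only multiplication by the $\phi_v$ and their differentials. So restriction $H\to C(\cA)$ is a homotopy equivalence in $\cQ$.

For $\tau=(v_0,\dots,v_k)$, consider the Whitney form
\[ w_\tau=k!\sum_i(-1)^i\phi_{v_i}\,\dd\phi_{v_0}\wedge\dots\wedge\widehat{\dd\phi_{v_i}}\wedge\dots\wedge\dd\phi_{v_k}. \]
It has compact support in $U_\tau$, and $\dd w_\tau$ is the Whitney form of the coboundary of $\tau$. By Stokes' theorem, the integrals $\int w_\tau\wedge\alpha\wedge\overline\beta$, taken with the usual signs and shifted by $p$, define a form on $\cA$. It restricts to the form of $\cS$, because for a top simplex $\tau$ the integral of $w_\tau$ over each lift is one. Its sum over the vertices is the intersection pairing on $H$.

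Let $\cS\to I$ be a finite injective model. By Lemma \ref{lem.systems}(1), it extends up to homotopy to an equivalence $\cA\to I$, which preserves forms up to homotopy. The induced map $H\to\Gamma I$ also preserves forms up to homotopy. It is a homotopy equivalence, since $H\to C(\cA)\to C(I)$ and $\Gamma I\to C(I)$ are. All the maps and homotopies used here move supports by a bounded number of simplices. They therefore commute in $\cQ$ with multiplication by $e$, where $e$ acts on $I_\tau^N$ by $e(\hat\tau)$. Thus $eH^N$ is homotopy equivalent, with its form, to $e(\Gamma I)^N$, and the latter computes $\sign(\cS\otimes E)$.

It remains to compute the signature of $eH^N$. Put $\eth=\dd+\dd^*$. With respect to the $L^2$-product, the intersection pairing is represented by the grading operator $\Sigma_0$ of the signature complex. In the middle degree $\Sigma_0=i^{p^2}*$, as in \eqref{eq.form}. The unitary map $J=(1+\dd^*\dd)^{-1/2}\colon L^2\to H$ transforms the differential and the form of $H$ into
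\[ b=\dd(1+\eth^2)^{-1/2},\qquad\Sigma=(1+\eth^2)^{-1/2}\Sigma_0. \]
In particular $\Sigma$ is compact, and $B\pm\Sigma=(1+\eth^2)^{-1/2}(\eth\pm\Sigma_0)$.

We have $\|[\eth,e]\|=O(1/n)$. The formula
\[ \eth(1+\eth^2)^{-1/2}=\frac2\pi\int_0^\infty\eth(1+s^2+\eth^2)^{-1}\,\dd s \]
shows that $b$ commutes with $e$ in $\cQ$. So does $J$, because its components as a map onto the graph of $\dd$ are $(1-b^*b)^{1/2}$ and $b$. By the same formula and the resolvent identity, the operators $B\pm\Sigma$ do not change in $\cQ$ if $\eth$ is replaced by $e\eth e+(1-e)\eth(1-e)$.

Hence $\sign(eH^N)$ is the relative index of the positive projections of $\eth_E\pm\Sigma_0$ on the $\kappa$-part, where $\eth_E=e\eth e$ is the twisted signature operator. Decompose into the eigenspaces of $\eth_E^2$. On an eigenspace with nonzero eigenvalue, $\eth_E+s\Sigma_0$ is invertible for all real $s$, so this eigenspace contributes zero. The kernel contributes the index.
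\end{proof}

\section{Unipotent Variations Twisted by a Sign Character}\label{sec.nc}

We now compute both characteristic classes in one special situation. Let $Y$ be a complex manifold of dimension $d$, and let $D=\bigcup_{j=1}^mD_j$ be a normal crossing divisor with smooth $D_j$. Write $\jmath\colon U\hookrightarrow Y$ for the complement and $x_j=c_1(\cO(D_j))$. Throughout this section we assume that the following data are given.
\begin{itemize}
\item A finite group $G$ acts on a complex manifold $Y'$ with quotient map $\pi\colon Y'\to Y$. The action is free over $U$. In suitable local coordinates, $\pi$ is given by $z_j=w_j^2$ for the equations $z_j$ of the branches of $D$, and by the identity in the other coordinates.
\item A character $\kappa\colon G\to\{\pm1\}$ takes the value $-1$ on each reflection $w_j\mapsto-w_j$.
\end{itemize}
Let $\LL$ be the $\kappa$-part of $\pi_*\Q$ on $U$. It is a variation of rank one and type $(0,0)$, with monodromy $-1$ around every $D_j$.

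Let $V$ be a complex local system on $U$ with a flat nondegenerate Hermitian form $h$, possibly indefinite. Assume that its local monodromies $\exp N_j$ are unipotent. The monodromy of $V\otimes\LL$ around a branch of $D$ is central in the local fundamental group and does not have the eigenvalue $1$. Therefore
\begin{equation}\label{eq.clean}
\jmath_!(V\otimes\LL)=R\jmath_*(V\otimes\LL),
\end{equation}
and this sheaf is self-dual of degree $d$.

If $v$ is a multivalued flat frame in a coordinate chart, then
\[ \tilde v=\exp\Big(-\sum_j\frac{\arg z_j}{2\pi}N_j\Big)v \]
is single-valued. These frames define a smooth bundle $\widetilde V$ on $Y$. The $N_j$ are skew-adjoint, so $h$ has a constant matrix in the frame $\tilde v$ and extends nondegenerately. Choose an orthogonal splitting $\widetilde V=\widetilde V^+\oplus\widetilde V^-$ into a positive and a negative subbundle.

\begin{thm}\label{thm.clean}
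We have
\[ \ell\big(\jmath_!(V\otimes\LL)\big)=\ch_{(2)}(\widetilde V^+-\widetilde V^-)\prod_{j=1}^m\frac1{\cosh x_j}. \]
\end{thm}

\begin{proof}
Let $g\colon P\to Y$ be a map from a closed oriented $2p$-manifold that is transverse to all intersections of the $D_j$. Then $Q=P\times_YY'$ is a closed oriented $G$-manifold with quotient $P$. We pull all data back without changing notation. Triangulate as in Proposition \ref{prop.index}, and measure distances with a fixed metric on $Q$. The set $D$ is a subcomplex, since it is the image of the points with nontrivial stabilizer. Moreover $\cS=\jmath_!\LL_\C[p]$.

\emph{Step 1: a path of systems.}
Let $\nabla^0$ be the flat connection of $V$. Let $\nabla^1$ be a smooth connection on $\widetilde V$ that preserves $h$ and the splitting. Put $\nabla^t=(1-t)\nabla^0+t\nabla^1$ away from $D$. This connection preserves $h$. In each of finitely many charts it has, in the frame $\tilde v$, the form
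\begin{equation}\label{eq.connection}
\nabla^t=\dd-(1-t)\sum_jN_j\frac{\dd\arg z_j}{2\pi}+O(1),
\end{equation}
with constant commuting nilpotent matrices $N_j$.

Put $A^t(\sigma)=\cS(\sigma)\otimes\widetilde V_{\hat\sigma}$, normed by the positive metric that $h$ and the splitting define. This space is zero if $\sigma\subset D$. For $\sigma\not\subset D$ and $\sigma\le\tau$, define the restriction map by that of $\cS$ and by parallel transport for $\nabla^t$ along the segment from $\hat\sigma$ to $\hat\tau$.

Since there are finitely many types of stars, this segment has length $O(1/n)$ and distance at least $c/n$ from $D$, for a constant $c>0$. Also $|\dd\arg z_j|=O(1/\operatorname{dist}(\cdot,D))$. Hence the variation of $\arg z_j$ along the segment is uniformly bounded. Write $2\pi a_j(\sigma,\tau)$ for its increment. By \eqref{eq.connection}, the parallel transport is
\begin{equation}\label{eq.transport}
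\exp\Big((1-t)\sum_ja_j(\sigma,\tau)N_j\Big)+O(1/n).
\end{equation}
Each $a_j$ is a cocycle, so $A^t$ is a system. Its restriction maps are Lipschitz in $t$, uniformly in $n$. The tensor product of $h$ with the form of $\cS$ is a form on $A^t$.

\emph{Step 2: the forms are perfect.}
We must show that the cones of the maps $A^t(\sigma)\to(A^t)^\vee(\sigma)$ have uniformly bounded contractions up to negligible errors. These cones have bounded dimension and bounded differentials. It therefore suffices to show that every limit of such cones, as $n\to\infty$, is acyclic.

Pass to a subsequence along which the chart is fixed, and the star of $\sigma$, its intersection with $D$ and the restriction of $\cS$ to it have a fixed type. We may also assume that the cocycles $a_j$ converge. By \eqref{eq.transport}, the limit of $A^t$ on the star is an actual sheaf $\jmath_!(V'\otimes\LL)[p]$, with a Hermitian local system $V'$. All monodromies of $V'$ are exponentials of linear combinations of the $N_j$, hence unipotent. So \eqref{eq.clean} holds for $V'$. The limit sheaf is therefore self-dual, and the limit cone is acyclic.

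\emph{Step 3: the two ends.}
The system $A^0$ is exactly the sheaf $\jmath_!(V\otimes\LL)[p]$. The system $A^1$ is the orthogonal sum of $\cS\otimes\widetilde V^+$ and of $\cS\otimes\widetilde V^-$ with the opposite form. By Lemma \ref{lem.paths} and Proposition \ref{prop.index},
\[ \sign\big(P;\jmath_!(V\otimes\LL)\big)=\frac1{|G|}\sum_{a\in G}\kappa(a)\sign(a,Q;E),\qquad E=\widetilde V^+-\widetilde V^-. \]
Here $\sign(a,Q;E)$ is the trace of $a$ on the twisted index.

\emph{Step 4: the fixed point formula.}
For $I\subset\{1,\dots,m\}$, let $Q_I$ be the preimage of $\bigcap_{j\in I}D_j$. Pairs consisting of an element $a$ and a component of its fixed set correspond to pairs consisting of a set $I$ and a component of $Q_I$. The element $a$ acts by $-1$ on the normal bundle and trivially on $E$, and $\kappa(a)=(-1)^{|I|}$. The normal bundle has Chern roots $x_j/2$, $j\in I$. Put $u_j=\tanh(x_j/2)$. By the $G$-signature theorem with coefficients \cite{as}, the contribution of $Q_I$ is
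\[ (-1)^{|I|}\Big\langle\ch_{(2)}(E)L^*(Q_I)\prod_{j\in I}u_j,[Q_I]\Big\rangle
=\Big\langle\ch_{(2)}(E)L^*(Q)\prod_{j\in I}(-u_j^2),[Q]\Big\rangle. \]
The logarithmic tangent bundle of $Y'$ is the pullback of that of $Y$. Consequently
\[ L^*(Q)=L^*(P)\prod_j\frac{\tanh x_j}{2\tanh(x_j/2)}=L^*(P)\prod_j\frac1{1+u_j^2}. \]
Sum over $I$, and use $\pi_*[Q]=|G|[P]$ and $(1-u_j^2)/(1+u_j^2)=1/\cosh x_j$. The theorem follows from the uniqueness in Lemma \ref{lem.ell}.
\end{proof}

Now suppose that $V$ underlies a variation and that $h=h_V$. By the nilpotent orbit theorem \cite{schmid}, the Hodge filtration extends to a filtration of $\overline V$ by subbundles. We compare these with $\widetilde V^\pm$ by truncating logarithms, a device that also appears in \cite{tan}.

\begin{lemma}\label{lem.bundles}
After shrinking $Y$, we have $[\widetilde V^+]-[\widetilde V^-]=\sum_p(-1)^p[\Gr_F^p\overline V]$ in topological $K$-theory.
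\end{lemma}

\begin{proof}
Choose Hermitian metrics on the $\cO(D_j)$, and let $s_j$ be the canonical sections. For small $\epsilon>0$, the formula
\[ \gamma=\exp\Big(\sum_j\frac{\log\min(1,|s_j|/\epsilon)}{2\pi i}N_j\Big) \]
does not depend on the chart, and it defines a continuous automorphism of the bundle $V$ over $U$. The Deligne extension has the frame $\overline v=\exp(-\sum_j\frac{\log z_j}{2\pi i}N_j)v$. Let $z'$ be the point obtained from $z$ by replacing each equation $z_j$ by $z_j\max(1,\epsilon/|s_j|)$. The functions $|z'_j|$ extend to positive continuous functions across $D$, and
\[ \gamma\overline v=\exp\Big(-\sum_j\frac{\log|z_j'|}{2\pi i}N_j\Big)\tilde v. \]
Thus $\gamma$ extends to an isomorphism $\overline V\to\widetilde V$. In the frame $\overline v$, the matrix of $\gamma^*h$ at $z$ is the matrix of $h$ at $z'$. For $z\in D$, the undetermined arguments of $z'$ may be chosen freely.

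We have $|z-z'|=O(\epsilon)$ and $|z'_j|\ge c\epsilon$. In the frame $\overline v$, the flags $F(z)$ and $F(z')$ are therefore at Euclidean distance $O(\epsilon)$. By the norm estimates \cite[Theorem 5.21]{cks}, the matrix of the Hodge metric at $z'$ and its inverse are $O(|\log\epsilon|^C)$ for some $C$. So the distance of the two flags in the Hodge metric at $z'$ tends to zero uniformly as $\epsilon\to0$. For small $\epsilon$, it follows that $\gamma^*h$ is nondegenerate on each $F^p(z)$ and definite of sign $(-1)^p$ on $F^p(z)\cap F^{p+1}(z)^\perp$. These subspaces form an orthogonal splitting of $\overline V$ into bundles isomorphic to the $\Gr^p_F\overline V$.
\end{proof}

\begin{cor}\label{cor.clean}
If $V$ is a variation on $U$ with unipotent local monodromy, then $\delta(IC_Y(V\otimes\LL))=0$.
\end{cor}

\begin{proof}
Since $V$ is unipotent, the Deligne extension of $V\otimes\LL$ is $\overline V\otimes\overline\LL$. The residues of $\overline\LL$ equal $1/2$, so $\overline\LL^{\otimes2}\cong\cO(-D)$ and $\ch_{(2)}(\overline\LL)=\prod_je^{-x_j}$. By (H4),
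\[ MHC_1(IC_Y(V\otimes\LL))=(-1)^d\lambda_1(\Omega^1_Y(\log D))\,[\overline\LL]\sum_p(-1)^p[\Gr^p_F\overline V]. \]
The residue sequence gives $[\Omega^1_Y(\log D)]=[\Omega_Y^1]+\sum_j(1-[\cO(-D_j)])$. Using Lemma \ref{lem.bundles}, we obtain
\[ MHT_{1,*}(IC_Y(V\otimes\LL))=(-1)^d\ch_{(2)}(\widetilde V^+-\widetilde V^-)\prod_j\frac{2e^{-x_j}}{1+e^{-2x_j}}\,L^*(Y)\cap[Y]. \]
The $j$-th factor of the product is $1/\cosh x_j$. By Theorem \ref{thm.clean} and Lemma \ref{lem.signs}(1), the right side is $L_*(IC_Y(V\otimes\LL))$.
\end{proof}

\section{The Class $IT_{1,*}$ as the $L$-Class of a Complex Space}\label{sec.main}

In this section we reduce the general case to Corollary \ref{cor.clean}.

\begin{thm}\label{thm.main}
Every Hodge module $M$ on a complex space $X$ satisfies
\[ MHT_{1,*}(M)=L_*(M)\quad\text{in }H^{\BM}_{2*}(X). \]
If $X$ is pure-dimensional, then $IT_{1,*}(X)=L_*(X)$.
\end{thm}

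\begin{proof}
A pairing on an intersection complex is determined by its restriction to a dense Zariski open set. So Lemma \ref{lem.signs}(1) gives $L_*(IC_X^H)=(-1)^{\dim X}L_*(X)$, and the second assertion follows from the first. We prove the following statement by induction on $k$.
\begin{enumerate}
\item[$(A_k)$] For all $X$, all $d$, and all $M$ whose support has dimension at most $d$, the class $\delta(M)$ vanishes in degrees $\ge2(d-k)$.
\end{enumerate}
The class $\delta(M)$ restricts to zero off the support of $M$, so it comes from the Borel-Moore homology of the support. This proves $(A_{-1})$. Assume $(A_{k-1})$. Only degree $2(d-k)$ remains to be treated, and \emph{modules whose support has dimension less than $d$ contribute nothing in this degree}.

\emph{Step 1: reduction to manifolds.}
By (H1), we may take $M=IC_Z(V)$ with $\dim Z=d$. After shrinking, there is a projective resolution $\rho\colon Y\to Z$ such that $V$ is smooth outside a normal crossing divisor $D=\bigcup_{j=1}^mD_j$ with smooth $D_j$. We may also assume that for some $l\ge1$, the $l$-th powers of all local monodromies are unipotent. The direct image of $IC_Y(V)$ consists of $M$ and modules with smaller support. By Proposition \ref{prop.defect}(1), it suffices to treat $IC_Y(V)$.

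For a variation $V$ on a manifold $Y$ of any dimension $d$, define $\Delta_Y(V)\in H^{2*}(Y)$ by
\[ (-1)^d\delta(IC_Y(V))=\Delta_Y(V)L^*(Y)\cap[Y]. \]
By $(A_{k-1})$, this class vanishes in degrees below $2k$. We must show that its component $\Delta^k_Y(V)\in H^{2k}(Y)$ is zero.

\emph{Step 2: three rules.}
\begin{enumerate}
\item[(a)] If $q\colon\widehat Y\to Y$ is a holomorphic submersion, then $\Delta^k_{\widehat Y}(q^*V)=q^*\Delta_Y^k(V)$.
\item[(b)] If $\pi\colon Y'\to Y$ is a finite branched cover of manifolds, then $\pi_*\Delta^k_{Y'}(V')=\Delta_Y^k(\pi_*V')$.
\item[(c)] Let $f$ be a meromorphic function on $Y$ that does not vanish identically on any component. Let $\Lambda$ be a rational local system on $\C^*$ with finite monodromy, regarded as a variation of type $(0,0)$. Then
\[ \Delta_Y^k(V\otimes f^*\Lambda)=\rk(\Lambda)\,\Delta^k_Y(V). \]
\end{enumerate}
For (a), the topological part of $\Delta$ commutes with $q^*$ by Lemmas \ref{lem.ell} and \ref{lem.signs}(1). For the Hodge-theoretic part, (H5), \eqref{eq.series} and Proposition \ref{prop.todd} give
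\[ MHT_{1,*}(IC_{\widehat Y}(q^*V))=(-1)^{\rk T_q}L^*(T_q)\cap q^!MHT_{1,*}(IC_Y(V)), \]
which is the required identity. Rule (b) is a case of Proposition \ref{prop.defect}(1).

For (c), consider the meromorphic function $u=1-t+tf$ on $Y\times\PP^1$ and the Hodge module $IC(V\otimes u^*\Lambda)$. Let $U\subset Y$ be the open set where $V$ is smooth and $f$ is a unit. The module is smooth near $U\times\{0,1\}$. Its nearby cycles restrict over $U$ to $V^{\oplus\rk\Lambda}[d]$ at $t=0$ and to $(V\otimes f^*\Lambda)[d]$ at $t=1$, with trivial monodromy. All other summands of the primitive parts have smaller support. So (c) follows from Proposition \ref{prop.defect}(2).

\emph{Step 3: creating meromorphic functions.}
Let $(Y,D)$ be as in Step 1, and let $s_j$ be the canonical section of $\cO(D_j)$. Fix an even integer $N\ge k$. Let $q\colon\widehat Y\to Y$ be the fiber product of the complements of the zero sections in the bundles $\cO(D_j)^{\oplus(N+1)}$, $j=1,\dots,m$. Its fibers are $2N$-connected, so $q^*$ is injective on $H^{2k}$. By (a), it suffices to show that $\Delta^k_{\widehat Y}(q^*V)=0$.

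On $\widehat Y$, the bundle $q^*\cO(D_j)$ has tautological sections $t_{j0},\dots,t_{jN}$ without common zero. The zero sets of all the $s_j$ and $t_{ji}$ are smooth and form a normal crossing divisor $\widehat D$. In other words, the map
\[ \widehat Y\longrightarrow(\PP^{N+1})^m,\qquad\big([s_j:t_{j0}:\dots:t_{jN}]\big)_j, \]
is transverse to all intersections of coordinate hyperplanes. For $l\ge1$, let $\pi_l\colon Y_l\to\widehat Y$ be the pullback of the self-map of $(\PP^{N+1})^m$ that raises all coordinates to the $l$-th power. Then $Y_l$ is a manifold, and $\pi_l$ is locally given by extracting $l$-th roots of the equations of the branches of $\widehat D$. It is the quotient map for the group $(\mu_l^{N+2}/\mu_l)^m$.

\emph{Step 4: unipotent monodromy.}
Suppose that $V$ has unipotent local monodromy along $D$. Then $q^*V$ has unipotent local monodromy along $\widehat D$. As $N$ is even, the product of all coordinates is a well-defined character $\kappa$ of $(\mu_2^{N+2}/\mu_2)^m$. The pair $(\pi_2,\kappa)$ satisfies the assumptions of Section \ref{sec.nc}. The associated local system is $\LL=f^*\Lambda$, where $\Lambda$ has rank one and monodromy $-1$, and
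\[ f=\prod_j\frac{s_jt_{j0}\cdots t_{jN}}{t_{j0}^{N+2}}. \]
By (c) and Corollary \ref{cor.clean},
\[ \Delta^k_{\widehat Y}(q^*V)=\Delta^k_{\widehat Y}(q^*V\otimes\LL)=0. \]
Thus $\Delta^k$ vanishes for all unipotent variations on normal crossing complements, in every dimension.

\emph{Step 5: quasi-unipotent monodromy.}
Take $l$ as in Step 1. Then $\pi_l^*q^*V$ is unipotent along the normal crossing divisor $\pi_l^{-1}(\widehat D)$. Away from $\widehat D$, the local system $\pi_{l*}\Q$ is the tensor product of the $(t_{ji}/s_j)^*\Lambda_l$, where $\Lambda_l$ is the direct image of $\Q$ under the $l$-th power map of $\C^*$. By Step 4, rule (b), and repeated use of rule (c),
\[ 0=\pi_{l*}\Delta^k_{Y_l}(\pi_l^*q^*V)=\Delta^k_{\widehat Y}(q^*V\otimes\pi_{l*}\Q)=l^{m(N+1)}\Delta^k_{\widehat Y}(q^*V). \]
This proves $(A_k)$ and completes the induction.
\end{proof}

\begin{cor}\label{cor.signature}
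Let $X$ be a compact complex space of pure dimension $d$. Then
\[ \sign(X)=\sum_p\chi(X,I\Omega_X^p). \]
If $d$ is even, then $\sign(X)\equiv(-1)^{d/2}\chi(IH^*(X))\pmod4$.
\end{cor}

\begin{proof}
The first formula follows by pushing Theorem \ref{thm.main} forward to a point. For the second, let $\chi_y(M)$ be the Euler characteristic of $MHC_y(M)$, where $M$ has weight $w$. We claim that $\chi_{-1}(M)$ is the Euler characteristic of the underlying perverse sheaf, and that $\chi_y(M)=(-y)^w\chi_{1/y}(M)$.

On a compact manifold, the first claim follows from the filtration of $\DR(M)$. The second follows from Serre duality, since a polarization makes $\Gr^F_p\DR(M)$ dual to $\Gr^F_{-p-w}\DR(M)$ \cite[2.4]{saito88}. Both claims pass to compact spaces by resolution, (H2), and induction on the dimension of the support. Here we use that the symmetry for $M_r$, which has weight $w-r$, gives the symmetry of weight $w$ for its Lefschetz string.

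For even $d$, the integers $\chi^p=\chi(X,I\Omega^p_X)$ thus satisfy $\chi^p=\chi^{d-p}$ and $\sum_p(-1)^p\chi^p=\chi(IH^*(X))$. So $\sign(X)-(-1)^{d/2}\chi(IH^*(X))$ is twice the sum of the $\chi^p$ with $p\not\equiv d/2\pmod2$. These occur in equal pairs.
\end{proof}

\section{The Classes $IT_{y,*}$ as Gysin Coherent Characteristic Classes}\label{sec.gysin}

We conclude with the Gysin formulas. The first holds for all $y$. Tor-independence need not be imposed on the structure sheaf, because by (H5) it is automatic for the sheaves that enter the definition of $IT_{y,*}$. The topological Gysin map $g^!$ is the cap product with the Thom class, as in \cite[Section 5]{bsw}.

\begin{thm}\label{thm.gysiny}
Let $X$ be a pure-dimensional closed analytic subspace of a complex manifold $W$. Let $f\colon W'\hookrightarrow W$ be a closed complex submanifold with normal bundle $N$ that is transverse to a complex Whitney stratification of $X$. Then the inclusion $g\colon X'=X\cap W'\hookrightarrow X$ satisfies
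\[ g^!IT_{y,*}(X)=T_y^*(N)\cap IT_{y,*}(X'). \]
\end{thm}

\begin{proof}
Let $(\cM,F)$ underlie $IC_X^H$, regarded as a module on $W$. By (H5), $(f^*\cM,f^*F)$ underlies a Hodge module, and $f_K^*[\Gr_q^F\cM]=[\Gr^F_qf^*\cM]$. By transversality, its perverse sheaf is $IC_{X'}$ and its generic variation is the constant one. So it is $IC^H_{X'}$. Let $c$ be the codimension of $W'$. Formula \eqref{eq.series} gives
\[ f_K^*MHC_y(IC^H_X)=(-1)^c\lambda_y(N^*)\,MHC_y(IC^H_{X'}). \]
Apply $\tau_*$ and Proposition \ref{prop.todd}. The resulting factor $\td(N)\ch(\lambda_yN^*)$ is the product of $a(1+ye^{-a})/(1-e^{-a})$ over the Chern roots $a$ of $N$. The normalization of $MHT_{y,*}$ replaces $a$ by $(1+y)a$ and divides by $(1+y)^c$. This turns the factor into $T^*_y(N)$.
\end{proof}

\begin{cor}
For every $y\in\Q$, the assignments
\[ (f\colon W'\hookrightarrow W)\longmapsto T_y^*(N_f),\qquad(i\colon X\hookrightarrow W)\longmapsto i_*IT_{y,*}(X) \]
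form a Gysin coherent characteristic class in the sense of \cite{bw,bsw}, with respect to the family of all inclusions of compact irreducible subvarieties in smooth varieties.
\end{cor}

\begin{proof}
For algebraic $X$, the class $IT_{y,*}(X)$ is a polynomial in $y$, is multiplicative, is invariant under isomorphisms, and has top component $[X]$; see \cite[Sections 2 and 7]{bsw}. Naturality under ambient inclusions is clear. Take Whitney transversality as the notion of transversality, which is admissible by \cite[Section 6]{bsw}. The Gysin axiom is then Theorem \ref{thm.gysiny}, pushed forward to $W'$.
\end{proof}

For $y=1$, the complex structures of the two spaces need not be related at all. We regard compact complex spaces as PL spaces by means of subanalytic triangulations.

\begin{thm}\label{thm.gysintop}
Let $X'$ and $X$ be compact pure-dimensional complex spaces. Let $g\colon X'\hookrightarrow X$ be a normally nonsingular inclusion of the underlying PL pseudomanifolds in the sense of \cite{banagl}, with compatibly oriented normal bundle $\nu$. Then
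\[ g^!IT_{1,*}(X)=L^*(\nu)\cap IT_{1,*}(X'). \]
\end{thm}

\begin{proof}
Banagl \cite[Section 3]{banagl} proved that $g^!L_*(X)=L^*(\nu)\cap L_*(X')$ for normally nonsingular inclusions of closed oriented even-dimensional PL Witt pseudomanifolds. Pure-dimensional complex spaces are Witt spaces, so we may apply Theorem \ref{thm.main} to both sides.
\end{proof}

\begin{remark}
No other value of $y$ admits a formula of this kind. Complex conjugation on $\PP^2$ is an orientation preserving normally nonsingular inclusion of codimension zero. It reverses the class of a line, and the component of $IT_{y,*}(\PP^2)$ in degree two is $\frac32(1-y)$ times that class.
\end{remark}

\end{document}
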